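# On the relative Langlands dual of a hyperspherical variety via Poisson ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex reductive group and $M$ an anomaly-free hyperspherical $G$-variety whose closed orbit has connected stabilizer. No polarization is assumed, and arbitrary Whittaker induction is allowed. We prove that the S-dual of $M$, the spectrum of its Plancherel algebra, is a hyperspherical variety for the Langlands dual group. In particular it is smooth. We also identify its generic stabilizer, its dual torus and its Arthur $\mathrm{SL}_2$. The proof uses no classification of hyperspherical varieties.

**Contents.** 1. Introduction. 2. Conventions. 3. Isotropy groups. 4. The Plancherel algebra. 5. Poisson ideals. 6. Proof of the Main Theorem. 7. A case study in type $E_7$.

## 1. Introduction

Ben-Zvi, Sakellaridis and Venkatesh [BZSV] organize the relative Langlands program around a conjectural duality between hyperspherical $G$-varieties $M$ and hyperspherical $\check G$-varieties $\check M$. They propose a recipe for $\check M$ when $M$ is a twisted cotangent bundle. In general, the existence of a dual is their Expectation 5.2.1.

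### 1.1. The unramified local conjecture and the S-dual

The local conjecture [BZSV, Conjecture 7.5.1] identifies the category generated by the Hecke translates of a basic object $\delta_M$ with perfect complexes on the shear of $\check M/\check G$. Lin, Pham and Yu [LPY] assume it for $M=T^*X$ and deduce its Iwahori version. The conjecture leaves no choice for $\check M$. Its ring of functions must be the *Plancherel algebra*
$$A=\bigoplus_{V\in\operatorname{Irr}\check G}\operatorname{Ext}^*(\mathrm{IC}_V*\delta_M,\delta_M)\otimes V .$$
The scheme $\operatorname{Spec}A$ is the *S-dual* of $M$ [BFN2, Nak, BDFRT]; see §4.1. S-duals are usually singular: that of $T^*G$ is the nilpotent cone. Both the duality and the local conjecture therefore rest on the following statement.

**Conjecture 1.1.** The S-dual of an anomaly-free hyperspherical variety is hyperspherical.

### 1.2. Main result

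Every hyperspherical variety is a Whittaker induction $M(G,H,e,S)$; see §2.1. We prove Conjecture 1.1 whenever $H$ is connected.

**Theorem 1.2.** Let $M=M(G,H,e,S)$ be hyperspherical and anomaly-free, with $H$ connected. Then $A$ is finitely generated, and $\check M=\operatorname{Spec}A$, with its cohomological grading, is a hyperspherical $\check G$-variety $M(\check G,\check H,\check e,\check S)$. Moreover:

1. (Generic orbits.) We have $\check M/\!/\check G=\mathfrak h/\!/H$. The generic stabilizer of $\check M$ is the dual group of $Z_G(T)/T$, where $T$ is a maximal torus of $H$.
2. (Closed orbit.) Let $L_0\subset L$ be the stabilizers of a generic point of $M$ and of its image in $\mathfrak g^*$. The torus dual to $L/L_0$ is a maximal torus of $\check H$, and $\check e$ is principal in the Levi subgroup $\check L$.

The conjecture has been established for particular families, usually together with an equivalence of categories.

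- *Cotangent bundles:* the group case [BF], Rankin–Selberg and orthogonal Gan–Gross–Prasad periods [BFGT, BFT], and linear periods [CDMN]. See [LPY, §1.2] for a longer list.
- *Whittaker inductions:* the principal case [FGV] and the Gaiotto models for general linear groups [TY].
- *Symplectic representations:* orthosymplectic pairs [Me].

The closest general result is due to Ginzburg [Gi], who uses pointwise purity to prove that the S-dual of $T^*(G/H)$ is normal. Proposed duals for simple $G$ are tabulated in [TWZ].

Theorem 1.2 concerns the Ext algebra. We do not prove formality of the underlying dg algebra, generation of the whole unramified category, or biduality. We compare $\check M$ with the recipe of [BZSV] only through (2).

### 1.3. Strategy of the proof

We show by induction that $A$ has no Poisson ideals other than $0$ and $A$. Finite generation and smoothness follow from this.

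Near a nonzero $a\in\mathfrak h/\!/H$, the scheme $\check M$ is induced from the S-dual of the fixed locus of $a$ in $M$. Such local models go back to [BFN1], and are used to study symplectic leaves of Coulomb branches in [We, SL]. By induction, a Poisson subvariety must therefore lie over $0$. It then forces $\check M$ to have a $\check G$-fixed point.

To exclude such a subvariety we pick a suitable isotropy torus of $M$. It provides functions on $\check M$ of degree at most one, and a point at which we can evaluate them. These functions either rule out a fixed point or span a symplectic vector space that no Poisson subvariety over $0$ can accommodate.

### 1.4. Organization

Section 2 fixes conventions. Section 3 is invariant theory and produces the isotropy torus. Section 4 constructs $A$ and its local models. Section 5 contains the induction, and Section 6 completes the proof. Section 7 gives an example.

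### 1.5. Notations

We work over $\mathbb C$. We write $L^+G$, $LG$ and $\mathrm{Gr}_G$ for the arc group, loop group and affine Grassmannian. The Satake sheaf of $V$ is $\mathrm{IC}_V$. A superscript denotes a centralizer or a fixed locus. The trace form $(\,,)$ of a faithful representation of $G$ identifies $\mathfrak g$ with $\mathfrak g^*$ and $\check{\mathfrak g}$ with $\check{\mathfrak g}^*$, and gives a norm on cocharacters.

## 2. Conventions

### 2.1. Hyperspherical data

A *datum* $\mathcal D=(G,H,e,S)$ consists of a connected reductive group $G$, an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak g$, a reductive subgroup $H$ centralizing it, and a symplectic $H$-module $S$ with moment map $\mu_S$. Its *Whittaker induction* is
$$M(\mathcal D)=G\times^HN,\qquad N=\{(y,s)\in\mathfrak g^e\times S:\ y|_{\mathfrak h}=\mu_S(s)\}\cong S\oplus\mathfrak g^e/\mathfrak h .$$
The moment map and the action of $c\in\mathbb G_m$ are
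$$\mu[g,y,s]=\operatorname{Ad}(g)(f+y),\qquad c\cdot[g,y,s]=[gc^{-h},\,c^2\operatorname{Ad}(c^h)y,\,cs].\tag{2.1}$$

A smooth affine graded Hamiltonian variety is *hyperspherical* if its generic orbits are coisotropic, its generic stabilizer is connected, its moment image meets the nilpotent cone, and its grading is neutral [BZSV, §3.5]. Neutrality means that $\mathbb G_m$ acts on the closed orbit and its symplectic normal bundle as in (2.1). Every such variety is some $M(\mathcal D)$ [BZSV, Theorem 3.6.1].

Let $\mathfrak g=\bigoplus\mathfrak g_i$ be the grading by $h$. Put
$$U=\exp\mathfrak g_{\ge1},\qquad U_+=\exp\mathfrak g_{\ge2},\qquad J=H\ltimes U,\qquad \tilde S=S\oplus\mathfrak g_1 .$$
The $H$-modules $\mathfrak g_i\cong\mathfrak g_{-i}$ are self-dual, and $\mathfrak g^e\cong\mathfrak g_0\oplus\mathfrak g_1$. So as virtual $H$-modules
$$N-\mathfrak h=\mathfrak g+\tilde S-2\mathfrak j=\mathfrak g_0+\tilde S-2\mathfrak h.\tag{2.2}$$

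### 2.2. The degree function

From now on $H$ is connected. Fix maximal tori $T\subset H$ and $T_G\supset T$ of $G$ with $h\in\mathfrak t_G$. For a self-dual $T$-module $Y$ with weights $w$, counted with multiplicity, put
$$|Y|(\lambda)=\sum_{w(\lambda)>0}w(\lambda),\qquad \varepsilon_Y(\lambda)=\prod_{w(\lambda)>0}w^{w(\lambda)}\in\mathbb C[\mathfrak t].$$
Let $d=|N|-|\mathfrak h|$. This piecewise linear function on $\mathfrak t_{\mathbb R}$ does not change when $(H,N)$ is replaced by a Luna slice. We write $d>0$ if it is positive away from $0$.

A self-dual $H$-module $Y$ is *anomaly-free* if $|Y|$ is even on coroots. The function $|Y|\bmod 2$ is additive on cocharacters, so the condition passes to connected reductive subgroups. It holds for $Y'\oplus Y'^*$ and for the Lie algebra of a reductive overgroup. Hence it passes to Luna slices, and from $(H,Y)$ to $(H^a,Y^a)$ for $a\in\mathfrak t$.

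We call $M$ anomaly-free if $N$, equivalently $\tilde S$, is so. This is the condition of [BDFRT], and it is implied by that of [BZSV, §5.1]. Then $d\bmod2$ factors through $\pi_1(H)$. We call $\mathcal D$ *admissible* if it satisfies the hypotheses of Theorem 1.2.

### 2.3. Quoted results

Besides Luna's slice theorem and the geometric Satake equivalence [MV], we use the following.

**(Q1)** [Lu] Let $K\subset\Gamma$ be reductive groups and $Y$ an affine $\Gamma$-variety. Then $Y^K/\!/\Gamma^K\to Y/\!/\Gamma$ is finite. A point of $Y^K$ has closed $\Gamma^K$-orbit if and only if it has closed $\Gamma$-orbit.

**(Q2)** [Lo1, Theorem 1.2.7], [Lo2, Theorem 1.1] If $M=M(\mathcal D)$ is coisotropic, then $M/\!/G$ is the quotient of a vector space by a finite linear group. It is finite over $\mathfrak g/\!/G$, and $M\to M/\!/G$ is equidimensional.

**(Q3)** [Lo2, §2.3] A closed orbit with nilpotent moment image in an affine symplectic Hamiltonian variety has a saturated analytic neighbourhood isomorphic to one of the zero section of a Whittaker induction.

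**(Q4)** [BF] We have $\bigoplus_V\operatorname{Ext}^*_{L^+G}(\mathrm{IC}_V,\mathrm{IC}_{\mathbb C})\otimes V=\operatorname{Sym}\check{\mathfrak g}$. Loop rotation deforms this algebra to $U_\hbar\check{\mathfrak g}$, and the two actions of $\check{\mathfrak g}$ on a Satake sheaf differ by $\hbar$ times the natural action on $V$. Without loop rotation, the Chern class of the determinant line bundle acts on $\mathrm{IC}_V$ as the tautological element of $\check{\mathfrak g}$ acts on $V$.

**(Q5)** [FGV] Let $e$ be principal and $\psi(u)=\operatorname{Res}(f,\log u)\,dt$. Then the cohomology of $e^\psi\otimes\mathrm{IC}_V$, $!$-restricted to $LU\cdot1\subset\mathrm{Gr}_G$, is $V^{\check G}$ in degree $0$.

## 3. Isotropy groups

Let $\mathcal D$ be admissible and $M=M(\mathcal D)$. The stabilizers and slices of $(G,M)$ are those of $(H,N)$. Let $L_0$ be the generic stabilizer.

### 3.1. Connectedness and fixed loci

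**Lemma 3.1.** In a self-dual anomaly-free module, the generic orbit is closed.

*Proof.* Compare the terminal modules of [Kn]. Let $Y$ be the nontrivial part of the slice at the principal Luna stratum. It is self-dual, anomaly-free, and has only constant invariants under the identity component of the stabilizer. So it is a sum of pairwise non-isomorphic irreducible symplectic modules.

Let $\chi$ be the highest weight of a summand. If $2\chi$ is not a root, then $v_\chi+v_{-\chi}$ has nonzero semisimple moment, which yields a nonconstant invariant. So the summands are standard modules of distinct symplectic factors. If there is one, then $|Y|=1$ on the coroot of a long root. Hence $Y=0$. ∎

**Lemma 3.2.** Every closed orbit in $M$ has connected stabilizer.

*Proof.* Write $N/\!/H=\mathfrak a/W$ by (Q2), and let $W'\subset W$ be generated by the reflections. The cover $\mathfrak a/W'\to\mathfrak a/W$ is étale in codimension one. By equidimensionality so is its pullback to the vector space $N$, which therefore splits. Since $\mathbb C[N]^H$ is integrally closed in $\mathbb C[N]$, we get $W'=W$. Thus $\mathbb C[N]^H$ is a polynomial ring. An irreducible element of it is not a proper power in $\mathbb C[N]$, because $H$ is connected.

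Let $(H',N')$ be a slice. By Lemma 3.1 and the connectedness of $L_0$, the group $\pi_0(H')$ acts faithfully on $N'/\!/H'^\circ$. It fixes the origin, where the quotient is smooth. If $\pi_0(H')\ne1$, purity of the branch locus gives a branch divisor through the origin, with ramification index $k>1$. Let $F\in\mathbb C[N]^H$ be the equation of its image. By the slice theorem and equidimensionality, the divisor of $F$ on $N$ is divisible by $k$. So $F$ is a $k$-th power, a contradiction. ∎

For $a\in\mathfrak t$ put $\mathcal D^a=(G^a,H^a,e,S^a)$. For a subtorus $T'\subset T$ define $\mathcal D^{T'}$ in the same way. Write $M^{T'}=M(\mathcal D^{T'})$, and let $\mathcal D_{T'}$ be the datum obtained by dividing $G^{T'}$ and $H^{T'}$ by $T'$.

**Lemma 3.3.** The data $\mathcal D^a$, $\mathcal D^{T'}$ and $\mathcal D_{T'}$ are admissible. Moreover, $e$ is principal in $G^T$ and $S^T=0$.

*Proof.* They are anomaly-free, so their generic orbits are closed. By (Q1) and (Q2), $\mathbb C[N^a]^{H^a}$ is finite over $\mathbb C[\mathfrak g^a]^{G^a}$, which gives coisotropy. By (Q1) and Lemma 3.2 the generic stabilizer is the centralizer of a torus in a connected group, so it is connected. For $\mathcal D_T$, coisotropy says that $\dim S^T+\dim(\mathfrak g^T)^e\le\operatorname{rk}G$. This gives the last claim. ∎

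Call $T'\ne1$ an *isotropy torus* if $\mathcal D_{T'}$ has trivial generic stabilizer. In that case let $L'\supset T_G$ be the Levi subgroup whose coroots are the coroots of $G$ lying in $\mathfrak t'$.

The moment map of $\mathcal D_{T'}$ is dominant. So a generic point $p\in M^{T'}$ can be moved by $G^{T'}$ until $\mu(p)$ is a generic element of $\mathfrak t_G\cap\mathfrak t'^\perp$. Then $G_{\mu(p)}=L'$, the orbit of $p$ is closed, and $G_p\subset L'$ has maximal torus $T'$.

**Lemma 3.4.** Suppose $L_0\ne1$, and conjugate a maximal torus $T_0$ of $L_0$ into $T$. Then $T_0$ is an isotropy torus, and $\mathfrak l_0=\mathfrak t_0+[\mathfrak l',\mathfrak l']$. The virtual $T_0$-modules $N-\mathfrak h$ and $-\mathfrak l_0$ differ by a trivial module.

*Proof.* The subspace $N^{T_0}$ meets the principal stratum. This gives the first claim and the density of $G\cdot M^{T_0}$. Hence $\mathfrak g_p^\perp=\operatorname{im}d\mu_p$ is the tangent space of $G(\mathfrak t_G\cap\mathfrak t_0^\perp)$, which gives the second claim. The third holds because the principal slice is trivial. ∎

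### 3.2. Generically free data

**Lemma 3.5.** Suppose $L_0=1$. Up to a trivial summand, the slice at a Luna stratum of codimension one is $(\mathbb G_m,\mathbb C_1\oplus\mathbb C_{-1})$ or $(\mathrm{SL}_2,\mathbb C^2\oplus\mathbb C^2)$. If $d>0$, only the first type occurs, and $M/\!/G=\mathfrak g/\!/G$.

*Proof.* We have $\dim M/\!/G=\operatorname{rk}G$, while the image of $M^{T'}$ has dimension at most $\operatorname{rk}G-\dim T'$. So the stabilizer $H'$ has rank one. The nontrivial part of the slice is self-dual, has dimension $\dim H'+1$, and has trivial generic stabilizer. This leaves the two listed modules, since $\operatorname{Sym}^3\mathbb C^2$ has generic stabilizer $\mathbb Z/3$.

The second type has $d=0$. If only the first occurs, the action on $M$ is free in codimension one, by equidimensionality. Then $\mu$ is smooth in codimension one, and so is $M\to\mathfrak g/\!/G$. The finite map $M/\!/G\to\mathfrak g/\!/G$ is therefore étale in codimension one, hence an isomorphism. ∎

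The inequality $d\ge0$ below is of the kind studied by Benoist and Kobayashi [BK].

**Proposition 3.6.** Suppose $L_0=1$ and $H\ne1$. Then $d\ge0$, and there is an isotropy torus $T'$ of rank one, with generator $\theta\in X_*(T')$, such that one of the following holds.

- (a) $d(\theta)=0$, $\theta$ is a coroot of $G$, and $-\theta\in W_H\theta$.
- (b) $d>0$ and $d(\theta)=1$. If a coroot of $G$ lies in $\mathfrak t'$, then it equals $\pm2\theta$, and $-\theta\notin W_H\theta$.

*Proof.* Let $\lambda$ minimize $d(\lambda)/\|\lambda\|$, with minimum $c$. Let $d^\lambda$ be the degree function of $(H^\lambda,N^\lambda)$. For small $\epsilon>0$,
$$2d(\lambda)+2\epsilon\, d^\lambda(\nu)=d(\lambda+\epsilon\nu)+d(\lambda-\epsilon\nu)\ge c\big(\|\lambda+\epsilon\nu\|+\|\lambda-\epsilon\nu\|\big).$$
Hence $d^\lambda\ge0$. If $c>0$, then $d^\lambda(\nu)>0$ for $\nu\notin\mathbb R\lambda$.

*Suppose $c\le0$.* Replace $(H,N)$ by a slice with $\dim H$ minimal among those whose minimum has the same sign, and let $\lambda$ be a minimizer for it. A generic $v\in N^\lambda$ has closed orbit, by Lemma 3.1 and (Q1), and $\lambda\in\mathfrak h_v$. Minimality gives $N^\lambda=N^H$. Then $d^\lambda=-|\mathfrak h^\lambda|$, so $\mathfrak h^\lambda=\mathfrak t$. Thus no nonzero weight of $N\oplus\mathfrak h$ vanishes at a minimizer.

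Near $\lambda$ we have $d=\sigma-2\rho$, where $\sigma$ and $2\rho$ are the sums of the weights of $N$ and $\mathfrak h$ that are positive on $\lambda$. Since $\lambda$ is a minimizer, $\sigma-2\rho=c\lambda/\|\lambda\|$.

If $c<0$, then $\sigma(\check\beta)<2$ for each simple coroot $\check\beta$. This number is nonnegative, because $\sigma$ is a highest weight in $\bigwedge N$. It is even, because $N$ is anomaly-free. So $\sigma$ is orthogonal to the roots, and $\|\sigma\|^2=c\,\sigma(\lambda)/\|\lambda\|\le0$. Then $N$ is trivial, contradicting $L_0=1$. This proves $d\ge0$.

If $c=0$, then $d$ vanishes on the closed chamber of $\lambda$ in the arrangement of weight hyperplanes. Its boundary must be $\{0\}$, so the slice has rank one and $|N|=|\mathfrak h|$. As the generic stabilizer is trivial, the slice is $(\mathrm{SL}_2,\mathbb C^2\oplus\mathbb C^2)$ up to a trivial summand. Its maximal torus $T'$ is an isotropy torus of $\mathcal D$, and $G_p\cong\mathrm{SL}_2$ for generic $p\in M^{T'}$. Since $G_p\subset L'$ and $L'$ has semisimple rank at most one, we are in case (a).

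*Suppose $c>0$.* The weights vanishing at $\lambda$ cut out the line $\mathbb R\lambda$, so this line comes from a subtorus $T'$. The datum $\mathcal D_{T'}$ has positive degree function, so it has trivial generic stabilizer by Lemma 3.4. A generic $p\in M^{T'}$ lies over a stratum of codimension one. By Lemma 3.5, $G_p=T'$ and $d(\theta)=1$.

Let $\check\alpha\in\mathfrak t'$ be a coroot. The map $d\mu_p$ induces a surjection from the slice onto $\mathfrak l'\cap\mathfrak t'^\perp$. So $\alpha(\theta)=\pm1$ and $\check\alpha=\pm2\theta$.

Suppose an element of $H$ inverts $\theta$. It preserves $M^{T'}$ and lies in $\dot s_\alpha G^{T'}$. So $\dot s_\alpha p$ lies in $M^{T'}$, and it has the same moment as $p$. Lemma 3.5 for $\mathcal D_{T'}$ gives $\dot s_\alpha p\in G^{T'}p$. This contradicts $G_p=T'$. ∎

## 4. The Plancherel algebra

Let $R=H^*_H(\mathrm{pt})=\mathbb C[\mathfrak t]^{W_H}$ and $\mathfrak c=\operatorname{Spec}R$. We use D-modules. Restrictions and tensor products are taken in the $!$-sense unless indicated.

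### 4.1. Construction

The group $J$ acts on $\tilde S$ by affine symplectic maps. Its moment map has degree at most two and equals $f$ on $\mathfrak u_+$. The variety $M$ is the Hamiltonian reduction of $T^*G\times\tilde S$ by $J$. Put $\psi(u)=\operatorname{Res}(f,\log u)\,dt$ for $u\in LU_+$.

Consider modules over the Weyl algebra of $\tilde S(\!(t)\!)$, and let $v$ be the vacuum module. The normally ordered moment map defines a strong action of $LJ$ on this category, twisted by a square root of the determinant line bundle of $\tilde S$ on $\mathrm{Gr}_H$. This is the construction of [BDFRT], with linear and constant terms added to the Hamiltonians. The subgroup $LU_+$ acts through $e^\psi$, and $v$ is $L^+J$-equivariant. Since $\tilde S$ is anomaly-free, the square root exists as a multiplicative factorizable super line bundle [BDFRT, §1.4]. We fix one.

The matrix coefficient $g\mapsto\operatorname{RHom}(v,gv)$ is a complex $\mathcal B$ on $\mathrm{Gr}_J$. It is equivariant for $L^+J$ and for $(LU_+,e^\psi)$. Composition gives an associative unital product $\mathcal B\,\tilde\boxtimes\,\mathcal B\to\mathrm{mult}^!\mathcal B$.

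The module $gv$ is the vacuum for the affine Lagrangian $g\tilde S[\![t]\!]$. A Koszul complex shows that $\operatorname{RHom}(v,gv)$ vanishes if the two Lagrangians are disjoint. Otherwise it is a line, in degree the codimension of their intersection. For $\lambda\in X_*(T)$ this says:
$$\mathcal B|_{LUt^\lambda}\ \text{ is }\ e^\psi\otimes\omega\,[-|\tilde S|(\lambda)]\ \text{ on }L^+U\cdot LU_+t^\lambda,\text{ and zero elsewhere.}\tag{4.1}$$

Let $j:\mathrm{Gr}_J\to\mathrm{Gr}_G$ be the inclusion. Define
$$E_V=\operatorname{Ext}^*_{L^+J}(\mathrm{IC}_V,j_!\mathcal B),\qquad A=\bigoplus_VE_V\otimes V .$$
The product of $\alpha\in E_V$ and $\beta\in E_{V'}$ is the composition
$$\mathrm{IC}_V*\mathrm{IC}_{V'}\xrightarrow{\alpha}j_!\mathcal B*\mathrm{IC}_{V'}=\mathcal B*_J\mathrm{IC}_{V'}\xrightarrow{\beta}\mathcal B*_Jj_!\mathcal B\to j_!\mathcal B,\tag{4.2}$$
where $*_J$ is $!$-convolution over $L^+J$. Thus $A$ is the algebra of §1.1 for the free $\mathcal B$-module $\delta_M=j_!\mathcal B$. For cotangent bundles and symplectic representations, adjunction turns this into the definition of [BFN2, Nak, BDFRT].

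We have $A^{\check G}=R$ and $E_V=\operatorname{Hom}_{\check G}(V,A)$. The unit of $\mathcal B$ and (Q4) give a homomorphism $\operatorname{Sym}\check{\mathfrak g}\to A$, which we call $\mu$. On invariants it is the restriction $\mathbb C[\mathfrak g]^G\to R$, which is finite.

Let $\gamma$ be the $\mathbb G_m$ acting on $\mathfrak g_it^n$ with weight $i+2n$ and on $St^n$ with weight $1+2n$. It preserves all the structures above. Imposing $\gamma$-equivariance gives an algebra $A_\hbar$.

**Lemma 4.1.** At each boundary point of $\mathrm{Gr}_J$ in $\mathrm{Gr}_G$, the character $\psi$ is nontrivial on the stabilizer in $LU_+$. Hence $j_!\mathcal B=j_*\mathcal B$.

*Proof.* Let $\chi=\det(\operatorname{Ad}|\mathfrak u)$, a character of $G^h$ that is trivial on $H$. By the closure relations of semi-infinite orbits [MV], a boundary point is $uy\cdot1$ with $u\in LU$, $y\in LG^h$ and $\operatorname{val}\chi(y)<0$.

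The character $\psi$ is $LU$-invariant. If it is trivial on the stabilizer, then $f'=\operatorname{Ad}(y^{-1})f$ lies in $\mathfrak g_{-2}[\![t]\!]$. So $\prod_{i>0}\det(\operatorname{ad}(f')^i:\mathfrak g_i\to\mathfrak g_{-i})$ is integral. But this product is a nonzero constant times $\chi(y)^2$, a contradiction. ∎

### 4.2. Parity

**Proposition 4.2.** The stratum $LU\cdot\mathrm{Gr}_H^\lambda$ contributes to $E_V$ a finitely generated free $R$-module $E_{V,\lambda}$. It lives in degrees that are at least $d(\lambda)$ and congruent to $d(\lambda)$ modulo $2$. As graded vector spaces, $E_{V,\lambda}\cong E_{V^*,-\lambda}$.

Consequently $E_V$ has a finite filtration with subquotients $E_{V,\lambda}$, and $A_\hbar$ is a flat deformation of $A$.

*Proof.* By Lemma 4.1, $E_V$ is the equivariant cohomology of $\mathrm{IC}_V\otimes\mathcal B$ on $\mathrm{Gr}_J$. The stratum fibres over $\mathrm{Gr}_H^\lambda$, which has dimension $|\mathfrak h|(\lambda)$, with fibre $LUt^\lambda$.

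*The bound.* The dimension formula for semi-infinite orbits [MV], applied to a Borel subgroup of $G^hU$, gives
$$2\dim(LUt^\lambda\cap\mathrm{Gr}_G^\nu)\le\dim\mathrm{Gr}_G^\nu-|\mathfrak g_0|(\lambda).$$
The costalks of $\mathrm{IC}_V$ on $\mathrm{Gr}_G^\nu$ lie in degrees at least $\dim\mathrm{Gr}_G^\nu$. So the cohomology of the fibre lies in degrees at least $|\mathfrak g_0|(\lambda)+|\tilde S|(\lambda)$. The base lowers this by $2|\mathfrak h|(\lambda)$, giving $d(\lambda)$ by (2.2).

*Parity.* By (4.1), the cohomology of the fibre is
$$P=R\Gamma(LU_+t^\lambda,\ e^\psi\otimes\mathrm{IC}_V),$$
up to a shift congruent to $|\tilde S|(\lambda)$. We show that $P$ lives in degrees congruent to $|\mathfrak g|(\lambda)$. Since $h$ rescales $\psi$, a shift of $P$ is the cohomology of $\mathrm{IC}_V$ relative to $\psi^{-1}(1)$. We may therefore compute it with $\ell$-adic sheaves over a finite field of large characteristic.

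Let $U_k$ be the group with Lie algebra $\bigoplus_{i\ge1}t^{-k(i-1)}\mathfrak g_i[\![t]\!]$, and extend $\psi$ to it trivially on $L^+U$. Let $\mathcal F_k$ be the intermediate extension of the Artin–Schreier sheaf on $U_k\cdot1$. The complex $\mathcal F_k*\mathrm{IC}_{V^*}$ is pure and equivariant for $(U_k,\psi)$, $T$ and $\gamma$.

Its costalk at $t^{-\lambda}$ is an integral over the finite type scheme $t^{-\lambda}\operatorname{supp}\mathrm{IC}_V$. For large $k$, Lemma 4.1 shows that the boundary of $U_k\cdot1$ does not contribute. So this costalk is a shift of $P$.

The conjugate of $\gamma$ by $t^{-\lambda}$ lies in $T\times\gamma$ and fixes $t^{-\lambda}$. It acts on the tangent space of $\mathrm{Gr}_G$ there with weights $i+2n$, $n<0$. The nonnegative weights have $i\ge2$, and for large $k$ they are tangent to the $U_k$-orbit. So this cocharacter, or its inverse, contracts a transversal slice to the orbit. By the standard contraction argument [MS, §2.3], the costalk is pure.

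Purity makes the $T$-equivariant version of $P$ free over $\mathbb C[\mathfrak t]$, with fibre $H^*(P)$. By the localization theorem and hyperbolic restriction, its localization is the analogous group for $G^T$, shifted by an integer congruent to $|\mathfrak g|(\lambda)$. That group is even by Lemma 3.3 and (Q5).

*Symmetry.* Inversion identifies the double quotients by $L^+U_+$ of $LU_+t^\lambda$ and $LU_+t^{-\lambda}$. It exchanges $\mathrm{IC}_V$ with $\mathrm{IC}_{V^*}$ and $\psi$ with $-\psi$. All the shifts above are even functions of $\lambda$.

Finally, $d\bmod2$ is constant on each component of $\mathrm{Gr}_H$. So all connecting maps vanish, with or without $\gamma$. ∎

### 4.3. Local models

Odd shifts and changes of square root twist the product of $A$ by a 2-cocycle on $\pi_1(H)$. We first work up to such twists.

For $a\in\mathfrak t$, let $\mathfrak c_a\subset\mathfrak t/W_{H^a}$ be the open set obtained by inverting the weights of $\mathfrak g\oplus S$ that are nonzero at $a$. It is étale over $\mathfrak c$ and contains $a$. Let $\check G^a\subset\check G$ be the Levi subgroup dual to $G^a$.

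**Proposition 4.3.** There are isomorphisms of $\check G$-algebras, compatible with $\mu$:

1. $A|_{\mathfrak c_a}\cong\operatorname{Ind}_{\check G^a}^{\check G}\big(A(\mathcal D^a)|_{\mathfrak c_a}\big)$.
2. $A\cong\operatorname{Ind}_{(G/T')^\vee}^{\check G}A(\mathcal D_{T'})\otimes\mathbb C[\mathfrak t']$, if $T'\subset T$ is central in $G$ and acts trivially on $S$.

*Proof.* (1) We follow [BFN1, §5]. Let $\iota$ denote the inclusions of the fixed loci $\mathrm{Gr}_{G^a}$ and $\mathrm{Gr}_{J^a}$. Put
$$\tilde E_V=\operatorname{Ext}^*_{L^+J^a}(\iota^*\mathrm{IC}_V,\,j_!\iota^!\mathcal B).$$
Formula (4.2) defines a product on these groups, using the restriction map $\iota^*(\mathrm{IC}_V*\mathrm{IC}_{V'})\to\iota^*\mathrm{IC}_V*\iota^*\mathrm{IC}_{V'}$.

The pushforward $\iota_*:\tilde E_V\to E_V\otimes_RH^*_{H^a}(\mathrm{pt})$ is an isomorphism over $\mathfrak c_a$, by the localization theorem. In (4.2) only $\beta$ has to be $L^+J$-equivariant. If $\beta=\iota_*\tilde\beta$, then $(\iota_*\tilde\alpha)\beta=\iota_*(\tilde\alpha\tilde\beta)$. So $\iota_*^{-1}$ is multiplicative on $A$.

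Next we map $\tilde E_V$ to $E_V(\mathcal D^a)$, using two morphisms.

- The first is $\mathrm{CT}(\mathrm{IC}_V)\to\iota^*\mathrm{IC}_V$. Here $\mathrm{CT}$ is hyperbolic restriction, which up to shifts is restriction of $V$ to $\check G^a$. This morphism is also defined on the Beilinson–Drinfeld Grassmannian. So it commutes with fusion, and hence with convolution once loop rotation is forgotten; compare [Mac].
- For the second, write $\tilde S=\tilde S^a\oplus Y\oplus Y^*$ as an $H^a$-module. Then $\iota^!\mathcal B$ is the tensor product of $\mathcal B(\mathcal D^a)$ with the ring object of $Y$. The latter maps to the dualizing complex by restriction to the zero section [BFN1, Lemma 5.11], [BFN2]. On costalks this is multiplication by a product of weights of $Y$.

Both morphisms become invertible on cohomology over $\mathfrak c_a$. All three maps commute with the Chern class of the determinant line bundle, so they respect $\mu$ by (Q4).

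(2) On reduced ind-schemes, $\mathrm{Gr}_G\to\mathrm{Gr}_{G/T'}$ is a covering with group $X_*(T')$. Both $\mathrm{Gr}_J$ and $\mathcal B$ are pulled back along it. Pushforward along it is restriction to $(G/T')^\vee$. Equivariance for $T'$ contributes the factor $\mathbb C[\mathfrak t']$. Compatibility with $\mu$ follows as in (1). ∎

Take $a$ generic and apply (2) to $T$. By freeness and (Q5), $A$ embeds in a twist of
$$\mathbb C[\check G/(G^T/T)^\vee]\otimes\mathbb C(\mathfrak t)\tag{4.3}$$
by a cocycle on $X_*(T)$.

The chosen square root and the one given by a $T$-polarization of $\tilde S$ are factorizable with the same bilinear form, so they have the same commutator. The commutator of the cocycle thus consists of Koszul signs in the parities of $|\tilde S|$ and $|\mathfrak g|$. These parities factor through $\pi_1(H)$. We twist $A$ and $A_\hbar$ once and for all so that $A$ is commutative. The cocycles remaining in Proposition 4.3 are then symmetric, hence trivial.

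Now $A$ is a graded domain of countable dimension. By Proposition 4.2 and (Q4) it has a Poisson bracket of degree $-2$, with moment map $\mu$. Put $\check M=\operatorname{Spec}A$, and call its fibre over $0\in\mathfrak c$ the *null fibre*. By (4.3), the generic fibre over $\mathfrak c$ is the single orbit $\check G/(G^T/T)^\vee$.

### 4.4. Monopole operators

Let $T'\subset T$ be a subtorus and $a\in\mathfrak t'$ generic. By Proposition 4.3, a point $\bar m$ in the null fibre of $\check M(\mathcal D_{T'})$ gives a point $m=(1,\bar m,a)$ of $\check M$, with $\mu(m)=\mu(\bar m)+a$.

An element $x\in E_V$ is an equivariant map $\check M\to V^*$. For an extremal weight $\nu$ of $V$, let $x_\nu\in A$ be its coordinate of weight $\nu$. We use dual bases for $V$ and $V^*$.

**Proposition 4.4.** Let $V$ be irreducible with extremal weight $\lambda\in X_*(T)$. There are $x\in E_V$ and $y\in E_{V^*}$ of degree $d(\lambda)$, and $c\ne0$, such that for every extremal weight $\nu\in X_*(T')$:

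- if $\nu\notin W_H\lambda$, then $x_\nu(m)=y_{-\nu}(m)=0$;
- if $\nu\in W_H\lambda$, then $x_\nu(m)\,y_{-\nu}(m)=c\,\dfrac{\varepsilon_N(\nu)}{\varepsilon_{\mathfrak h}(\nu)}(a)\ne0$.

If $-\lambda\in W_H\lambda$, we may take $y=x$.

*Proof.* The strata of extremal weights are open in the support of $\mathrm{IC}_V|_{\mathrm{Gr}_J}$. On the stratum of $\lambda$ the support is the smooth orbit $L^+Jt^\lambda$. By (4.1) and (2.2), its cohomology has a generator of degree $d(\lambda)$. By Proposition 4.2 this generator extends to a class $x$ vanishing on the other extremal strata. Construct $y$ in the same way from $-\lambda$.

The coordinate $x_\nu$ is computed by localization at the isolated fixed point $t^\nu$. The orbit contributes $\varepsilon_{\mathfrak j}(\nu)^{-1}$. The two morphisms in the proof of Proposition 4.3 contribute those factors of $\varepsilon_{\mathfrak g}(\nu)$ and $\varepsilon_{\tilde S}(\nu)$ that lie in the chosen unipotent radical and polarization. At $t^{-\nu}$ the complementary factors appear. So the product is a nonzero constant times $\varepsilon_{\mathfrak g}\varepsilon_{\tilde S}/\varepsilon_{\mathfrak j}^2=\varepsilon_N/\varepsilon_{\mathfrak h}$.

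At a point with generic moment $b\in\mathfrak t$, the product $x_\nu y_{-\nu}$ is the coefficient of $e^{\pm(\nu,b)}$ in the invariant $\langle e^\mu x,y\rangle$. This invariant is a $W_H$-invariant function of $b$, so the constant does not depend on $\nu$. ∎

## 5. Poisson ideals

### 5.1. Three lemmas

**Lemma 5.1.** If a Poisson prime ideal $\mathfrak p\subset A$ contains $R_{>0}$, then $\check M$ has a $\check G$-fixed point $o$ with $\mu(o)=0$.

*Proof.* The scheme $Y=\operatorname{Spec}A/\mathfrak p$ is $\check G$-stable and dominates the closure of a nilpotent orbit $O$. Choose a point $z\in Y$ over $O$. If $\xi$ centralizes $\mu(z)$, then $\xi|_O$ has zero differential at $\mu(z)$. So the vector field $\{\xi,\cdot\}$ on $Y$ vanishes at $z$.

The orbit of $z$ thus gives a homomorphism $A\to\mathbb C[\tilde O]$ for a finite cover $\tilde O$ of $O$. The boundary of $O$ has codimension at least two, so $\mathbb C[\tilde O]$ is finite over $\mathbb C[\overline O]$. Every point of its spectrum above $0$ is fixed. ∎

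For finitely generated algebras the next lemma is due to Seidenberg [Se].

**Lemma 5.2.** If $A$ has no nonzero proper Poisson ideal, then it is finitely generated and $\check M$ is smooth and symplectic.

*Proof.* Let $n$ be the transcendence degree of $A$, and $\mathfrak m$ a maximal ideal. Its residue field is $\mathbb C$. For $g\ne0$ there is a word $D$ in Hamiltonian derivations with $Dg\notin\mathfrak m$. In particular $\bigcap_k\mathfrak m^k=0$.

Let $\alpha\in\Omega_A^{n+1}$. It is killed by some $g\ne0$. Apply a shortest such word $D$ to $g\alpha=0$. The Leibniz rule gives $(Dg)\alpha\in\mathfrak m\,\Omega_A^{n+1}$. Hence $\dim\mathfrak m/\mathfrak m^2\le n$.

Let $\mathfrak n$ be a maximal $\check G\times\mathbb G_m$-stable ideal. Then $A/\mathfrak n$ is the ring of functions on a homogeneous affine variety [Mag]. On this smooth variety $\mathfrak n/\mathfrak n^2$ is an equivariant sheaf whose fibre embeds in $\mathfrak m/\mathfrak m^2$, for $\mathfrak m\supset\mathfrak n$. So it is coherent.

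Choose a finitely generated stable subalgebra $B\subset A$ surjecting onto $A/\mathfrak n^2$. It surjects onto every $A/\mathfrak n^k$. Each $\check G\times\mathbb G_m$-isotypic component of $A$ is finite-dimensional, so it meets $\mathfrak n^k$ trivially for large $k$. Hence $B=A$, and $\check M$ is smooth.

The degeneracy locus of the bracket is a Poisson subscheme. The bracket is generically nondegenerate, by (4.3) and Lemma 5.3 below. So this locus is empty. ∎

**Lemma 5.3.** Suppose two Poisson structures on a smooth irreducible $\check G$-variety have the same moment map. If one is symplectic with coisotropic generic orbits, the other is symplectic.

*Proof.* Their difference lies in $\bigwedge^2\ker d\mu$, and $\ker d\mu$ is generically isotropic. So they have the same top exterior power. ∎

If the S-duals on the right of Proposition 4.3 are symplectic, the induced varieties carry standard symplectic forms: the cross-section form in (1), and Hamiltonian induction in (2). Their generic orbits are coisotropic by (4.3). So Lemma 5.3 applies to them.

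### 5.2. The induction

**Theorem 5.4.** For admissible $\mathcal D$, the algebra $A$ is finitely generated and $\check M$ is smooth and symplectic. If $L_0=1$, the null fibre contains a $\check T_G$-fixed point.

*Proof.* We argue by induction on $\dim G+\dim S$. If $H=1$, then $A=\mathbb C$. If a nontrivial subtorus of $T$ is central in $G$ and acts trivially on $S$, we use Proposition 4.3(2).

Otherwise $\mathcal D^a$ is smaller than $\mathcal D$ for every $a\ne0$. By Proposition 4.3(1), the complement $\check M^\circ$ of the null fibre is then an irreducible smooth symplectic variety. A nonzero proper Poisson ideal has no zeros on $\check M^\circ$. It is therefore contained in a Poisson prime $\mathfrak p\supset R_{>0}$. By Lemma 5.2 it suffices to exclude $\mathfrak p$ and to prove the last assertion of the theorem.

*The test point.* Let $T'$ be an isotropy torus, and put $\check K=\ker(\check T_G\to\check T')$. The centralizer of $\check K$ is $\check L'$. By induction the null fibre of $\check M(\mathcal D_{T'})$ contains a $\check K$-fixed point $\bar m$. Its moment is nilpotent and fixed by a maximal torus, so it is zero. Thus $m=(1,\bar m,a)$ is fixed by $\check K$, and $\mu(m)=a$.

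Let $\Sigma$ be the component of $(\check M^\circ)^{\check K}$ through $m$. It is symplectic and stable under $\check L'\times\mathbb G_m$.

Given $0\ne\lambda\in X_*(T')$, take $x,y$ as in Proposition 4.4. Let $V'\subset V$ be the irreducible $\check L'$-submodule generated by the weight space of $\lambda$. Let $x',y'$ be the components of $x,y$ corresponding to $V'$ and its dual.

A *test function* is a nonconstant $\check L'$-invariant polynomial in the $\check K$-invariant coordinates of $(x,y,\mu)$, homogeneous both as a polynomial and for the grading. By (Q1), on $\Sigma$ it is integral over the $\check G$-invariant polynomials in $(x,y,\mu)$. This has two consequences.

**(A)** *If a test function of degree $0$ is nonzero at $m$, then $\mathfrak p$ does not exist.*

Indeed, it satisfies a monic equation whose other coefficients are $\check G$-invariant polynomials of degree $0$ without constant term. These are constant on $\check M$. They vanish at the point $o$ of Lemma 5.1, where $x=y=\mu=0$. So the test function vanishes at $m$.

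**(B)** *Let $\dim T'=1$, and let a $\check K$-invariant $F\in A$ restrict on $\Sigma$ to a test function of degree $k>0$. If $F(m)\ne0$, its Hamiltonian vector at $m$ is a nonzero multiple of the action vector of $a$. If $F(m)=0$, this vector is zero.*

Indeed, $\mu(\Sigma)$ lies in $\check{\mathfrak l}'\cap\check{\mathfrak k}^\perp$, which has rank one. So $F|_\Sigma$ is integral over $\mathbb C[(\mu,\mu)]$. By homogeneity $F^4=c\,(\mu,\mu)^k$ on $\Sigma$ for a constant $c$. The Hamiltonian vector field of $F$ is tangent to $\Sigma$, so it is determined there by this identity.

*Case 1: $L_0\ne1$.* Take $T'=T_0$. By Lemma 3.4, for $\nu\in X_*(T_0)$ we have $d(\nu)=-|\mathfrak l_0|(\nu)$ and $\varepsilon_N(\nu)/\varepsilon_{\mathfrak h}(\nu)=\varepsilon_{\mathfrak l_0}(\nu)^{-1}$ on $\mathfrak t_0$.

If $\lambda\ne0$ is central in $L_0$, then $x_\lambda y_{-\lambda}$ is a test function of degree $0$. It is nonzero at $m$.

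If $\lambda$ is a short coroot of a simple factor of $L_0$, then the weights of $V'$ are $W_{L_0}\lambda$ and $0$. Put $k=|\mathfrak l_0|(\lambda)=\dim\mathrm{Gr}_{L_0}^\lambda>0$. The test function $\langle\mu^kx',y'\rangle$ has degree $0$. Its value at $m$ is
$$\pm c\sum_{\nu\in W_{L_0}\lambda}\frac{(\nu,a)^k}{\varepsilon_{\mathfrak l_0}(\nu)(a)} .$$
The sum is the localization formula for the degree of an ample line bundle on $\overline{\mathrm{Gr}}{}^\lambda_{L_0}$; the base point contributes $0$. So the value is nonzero.

At least one such $\lambda$ exists, and (A) excludes $\mathfrak p$.

*Case 2: Proposition 3.6(a).* Take $\lambda=\theta$ and $y=x$. Since $d\ge0$, the algebra $A$ is nonnegatively graded and $\{A_0,A_0\}=0$. Here $V'\cong[\check{\mathfrak l}',\check{\mathfrak l}']\cong\mathfrak{sl}_2$. We regard $x'$ as an $\mathfrak{sl}_2$-valued function of degree $0$. Both root components of $x'(m)$ are nonzero.

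Put $F=(x',\mu)$. On functions in $A_0$, the Hamiltonian vector of $F$ at $m$ acts as the Lie algebra element $\pm x'(m)$. In particular it kills $x'$. Since $[a,x'(m)]\ne0$, (B) forces $F(m)=0$. So $x'(m)$ is orthogonal to $a$, and therefore it is a nonzero semisimple element. Applying (A) to $(x',x')$ excludes $\mathfrak p$.

By (B) again, the Hamiltonian vector of $F$ at $m$ is zero. So $x'(m)$ fixes the point $\lim_{c\to0}c\cdot m\in\operatorname{Spec}A_0$ of the null fibre. Together with $\check{\mathfrak k}$ it spans a Cartan subalgebra. This proves the last assertion.

*Case 3: Proposition 3.6(b).* We first show that $A_0=\mathbb C$. As $d>0$, a class $z\in E_V$ of degree $0$ comes from the stratum $\lambda=0$. By (4.3) it descends to an equivariant function on the generic coadjoint orbit $\check G/\check G^T$ in the image of $\mu$. Its coordinates Poisson commute, so its fibres are coisotropic. But the stabilizer of a zero weight vector is reductive, so its fibres are also symplectic. Hence $z$ is constant on the orbit, and $z=0$ unless $V$ is trivial.

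Thus $\check M$ is a cone, and its vertex is the required fixed point.

Take $\lambda=\theta$, and $y=x$ if $-\theta\in W_H\theta$. Either $V'$ is a line, or it has weights $\pm\theta$ and $x_{-\theta}(m)=0$. In both cases the test function $\langle x',y'\rangle$ takes the value $x_\theta(m)y_{-\theta}(m)\ne0$ at $m$. By (Q1), some nonconstant homogeneous $\check G$-invariant polynomial $F$ in $(x,y)$ is nonzero at $m$.

Let $\mathbb V\subset A_1$ be spanned by the coordinates of $x$ and $y$. The bracket is a skew form $\mathbb V\times\mathbb V\to A_0=\mathbb C$. We claim that it is nondegenerate.

If not, its radical contains the coordinates of a nonzero $z$ which is $x$, $y$, or a combination of them when $V\cong V^*$. By Proposition 4.4, one of $z_{\pm\theta}$ is nonzero at $m$. By (B) its bracket with $F$ is nonzero. But $F$ is a polynomial in $\mathbb V$, so it commutes with the radical. This proves the claim.

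So $\operatorname{Sym}\mathbb V$ has no nonzero proper Poisson ideal, and $\operatorname{Sym}\mathbb V\to A/\mathfrak p$ is injective. This is impossible, since $F\in R_{>0}\subset\mathfrak p$. ∎

## 6. Proof of the Main Theorem

By Theorem 5.4, $\check M$ is a smooth affine symplectic variety. By (4.3) it has the quotient and the connected generic stabilizer stated in Theorem 1.2(1). Its generic orbits are coisotropic, because $R$ is finite over $\mathbb C[\check{\mathfrak g}]^{\check G}$. The null fibre maps to the nilpotent cone. It remains to check neutrality and (2).

*Neutrality.* The torus $Z=\operatorname{Hom}(\pi_1(H),\mathbb G_m)^\circ$ acts on $A$ through the components of $\mathrm{Gr}_H$. Its Lie algebra is the degree two part $R_2$. On the generic model (4.3) one sees that its action is the Hamiltonian flow of $R_2$. So $\check G^+=\check G\times Z$ acts in a Hamiltonian way. The closed orbit in the null fibre is the same for $\check G^+$ and for $\check G$.

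By (Q3), a neighbourhood of this orbit is isomorphic to one in a Whittaker induction $M^+$ for $\check G^+$. Let $\mathsf E$ and $\mathsf E'$ be the Euler fields of $\check M$ and $M^+$. Their difference is invariant and preserves the symplectic form and the moment map.

The corresponding one-form is closed and vanishes on orbits. We may assume that the neighbourhood retracts onto the closed orbit, so this form is exact. Hence
$$\mathsf E'=\mathsf E+\Big\{\sum_{k\ge2}\phi_k,\ \cdot\ \Big\},\qquad\phi_k\in R_k .$$

The Hamiltonian fields of invariants commute, and that of $\phi_k$ has degree $k-2$. So the formal flow of $\pm\sum_{k>2}\phi_k/(k-2)$ conjugates $\mathsf E'$ to $\mathsf E+\{\phi_2,\cdot\}$ on $A\otimes_R\hat R$. Passing to locally finite vectors gives $\check M\cong M^+$. The two gradings differ by the central element $\phi_2\in\operatorname{Lie}Z$.

For both gradings, dual $\check G^+$-modules have the same graded multiplicity. For $\check M$ this is Proposition 4.2. For $M^+$ it holds because the fibre of the Whittaker induction is self-dual in each degree, and the $\check h$-weights of any module are symmetric.

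Suppose $\phi_2$ acts by $s$ on an irreducible module whose lowest degree in $A$ is $k$. Comparing the module with its dual gives $k+s=k-s$, so $s=0$. The gradings therefore agree, and $\check M$ is neutral. It is thus hyperspherical, of the form $M(\check G,\check H,\check e,\check S)$.

*The closed orbit.* If $L_0=1$, the $\check T_G$-fixed point of Theorem 5.4 has closed orbit by (Q1), and its moment is zero. This is (2).

Suppose $L_0\ne1$. Use the test point $m$ for $T_0$, so that $L'=L$ and $\check K$ is dual to $L/L_0$. The component of $\check M^{\check K}$ through $m$ is $\mathbb G_m$-stable. By (Q1) it contains a point $m_0$ of the closed orbit in the null fibre.

The test functions of Case 1 have degree $0$ and are integral over $R$. So they are constant on this component, and nonzero at $m_0$.

For each simple factor of $\check L$, it follows that $\mu(m_0)^k\ne0$ on $V'$. Here $k$ is the value of the principal neutral element on the dominant short root. That root has full support, so any other nilpotent orbit has smaller value on it. Hence $\mu(m_0)$ is principal in $\check{\mathfrak l}$.

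The reductive group $\check H\cap\check L$ centralizes $\mu(m_0)$, so its identity component is central in $\check L$. Since $x_\lambda(m_0)\ne0$ for every nonzero central cocharacter $\lambda$ of $L_0$, this identity component is $\check K$. As $\check H\cap\check L$ is the centralizer of $\check K$ in $\check H$, the torus $\check K$ is maximal in $\check H$. This proves Theorem 1.2. ∎

## 7. A case study in type $E_7$

**Corollary 7.1.** If $\mathcal D$ is admissible and $d>0$, then $\check M$ is a symplectic representation of dimension $\dim G-\dim G^T+2\dim T$. It contains the irreducible module of extremal weight $\theta$ for every $\theta\in X_*(T)$ with $d(\theta)=1$.

*Proof.* We have $L_0=1$ by Lemma 3.4, so $A_0=\mathbb C$ by Case 3. A smooth cone with a symplectic form of degree $2$ is a vector space with coordinates of degree $1$. Now use Theorem 1.2(1) and Proposition 4.4. ∎

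Let $G$ be adjoint of type $E_7$, let $e$ be principal in a Levi subgroup of type $E_6$, and take $H=\mathrm{PGL}_2$ and $S=0$. This is the $E_7$ model of Wan and Zhang [WZ].

Here $N=\mathfrak h\oplus\mathfrak h\oplus\mathbb C^4$. The action is generically free and $\dim M=140=\dim G+\operatorname{rk}G$, so the datum is admissible. The lattice $X_*(T)$ is generated by the minuscule coweight $\theta$, and $d(\theta)=2-1=1$. Since $133-79+2=56$, the S-dual is the $56$-dimensional representation of $\check G$.
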